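\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{C}P}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Top}{\operatorname{Top}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}
\title[The Kervaire Invariant Problem for $\CP^m$]
{Homeomorphism Classification of Smooth Homotopy Complex Projective Spaces and the Kervaire Invariant Problem for $\CP^m$}
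\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $m\ge 3$ outside an explicit set of $86$ integers, a closed smooth manifold homotopy equivalent to $\CP^m$ is determined up to homeomorphism by its Pontryagin classes. In particular, in all but finitely many dimensions a manifold tangentially homotopy equivalent to $\CP^m$ is homeomorphic to it. We also prove that only finitely many Kervaire spheres carry a smooth free circle action. Both results rest on an extension of the Hill--Hopkins--Ravenel theorem from framed manifolds to tangential normal maps onto $\CP^{2^j-1}$, for $j\ge 80$. The main new ingredient is a detection theorem proved by Frobenius descent on the moduli stack of formal groups.
\end{abstract}
\maketitle

\section{Introduction}

Closed smooth manifolds homotopy equivalent to $\CP^m$ are the orbit spaces of smooth free circle actions on homotopy spheres. Hsiang \cite{Hsi66} distinguished infinitely many of them by their Pontryagin classes. Sullivan classified the PL homotopy complex projective spaces by splitting invariants, and the same invariants classify the topological ones (see \cite[\S14C]{Wal99}). Half of these invariants are signatures, which carry the same information as the Pontryagin classes. The other half are Kervaire invariants, and for topological manifolds they can be prescribed freely. Which values occur for \emph{smooth} manifolds is a form of the Kervaire invariant problem. Brumfiel \cite{Bru71} studied it for $m\le 6$.

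Kasilingam \cite[Theorem C]{Kas26} showed that a smooth manifold tangentially homotopy equivalent to $\CP^m$ must be homeomorphic to $\CP^m$ when $m=5,6,7$, and need not be when $m=4,8$. We show that such failures occur in only finitely many dimensions. Put
\[
\cE=\{4,8,9,10\}\cup\{16,17,\dots,22\}\cup\{2^j : 5\le j\le 79\}.
\]
We regard the Pontryagin classes of a homotopy $\CP^m$ as multiples of the even powers of a generator of $H^2$.

\begin{thma}
Let $m\ge3$ and $m\notin\cE$.
\begin{enumerate}
\item Two closed smooth manifolds homotopy equivalent to $\CP^m$ are homeomorphic if and only if they have the same Pontryagin classes.
\item Every closed smooth manifold tangentially homotopy equivalent to $\CP^m$ is homeomorphic to $\CP^m$.
\end{enumerate}
For $m\in\cE$, the smooth homotopy $\CP^m$'s with given Pontryagin classes fall into at most two homeomorphism types.
\end{thma}

A related question is whether a Kervaire sphere can carry a smooth free circle action. Brumfiel \cite{Bru71} showed that it cannot in dimension $9$. Igarashi and Kitada \cite{IK04,Kit06} treated many dimensions $4k+1$, always assuming that $4k+4$ is not a power of $2$. The congruence for $p_1$ behind these results was proved in general by Kitada and Nagura \cite{KN16}. The point of the next theorem is that it includes the dimensions $2^{j+1}-3$.

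\begin{thmb}
Let $m\ge 23$ be odd, and not of the form $2^j-1$ with $j\le79$. Then the Kervaire sphere of dimension $2m-1$ admits no smooth free circle action.
\end{thmb}

Both theorems are deduced in Section~\ref{s:class} from the following one. There we also determine which topological homotopy $\CP^m$'s are smoothable, for even $m\notin\cE$ (see Corollary~\ref{smoothable}).

\begin{thmc}\leavevmode
\begin{enumerate}
\item For $j\ge80$, the Kervaire surgery obstruction $[\CP^{2^j-1},SF]\to\Z/2$ is zero.
\item Let $m\ge3$ lie outside $\cE$ and not be of the form $2^j-1$ with $j\le 79$. Then the map $[\CP^m,SF]\to[\CP^m,F/\Top]$ is zero. Consequently the group $\mathcal C(\CP^m)$ of concordance classes of smooth structures is isomorphic to $[\CP^m,SF]$.
\end{enumerate}
\end{thmc}

Hou, Kong and Xu \cite{HKX26} give a sufficient condition, in terms of skeletal filtration, for a stable cohomotopy class of $\CP^m$ to define a smooth structure. By Part (2), no condition is needed outside finitely many dimensions.

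For classes supported on the top cell, Part (1) is the theorem of Hill, Hopkins and Ravenel \cite{HHR16} in the range $j\ge80$. That theorem does not extend formally to manifolds which are not framed: Kervaire invariant one occurs in arbitrarily large dimensions $2^{j+1}-2$ for oriented manifolds immersed in codimension two \cite{CJM85}.

From \cite{HHR16} we take the Gap Theorem, and the strategy of evaluating Adams--Novikov classes on a cyclic group of automorphisms of a Lubin--Tate formal group. This strategy goes back to Ravenel's work at odd primes. The Detection Theorem of \cite{HHR16} relies on the computation of the Adams--Novikov $2$-line of the sphere, and we have no such computation for $\CP^m$. We replace it by a Frobenius descent argument (see Theorem~\ref{descent}) combined with a symmetry of order three (see Section~\ref{s:detect}). We also need an orientation theorem (see Proposition~\ref{orient}). Results of this type are due to Kitchloo and Wilson \cite{KW15} for the group of order two and to Duan, Li and Shi \cite{DLS22} in general. The bound in \cite{DLS22} is doubly exponential in the height, and we require a singly exponential one.

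The number $80$ comes from the method. One expects Theorem~C(1) to hold for all $j\ge7$, but we do not prove this. The dimensions $m=4,8$ are true exceptions to Theorem~A by \cite{Kas26}. We do not decide the other values in $\cE$.

\subsection*{Notation}
\begin{itemize}
\item $SF$, $F/O$ and $F/\Top$ are the usual spaces of surgery theory \cite{MM79}, with the Whitney sum.
\item $L$ is the Hopf line bundle and $x$ is its Euler class in the cohomology theory at hand. The Thom spectrum of a virtual bundle $V$ over $Y$ is $Y^V$, and $X_w=(\CP^{w-1})^{-wL}$.
\item The \emph{weight} of an element is half its internal homological degree. Thus $v_n$ and $t_n$ have weight $2^n-1$, and $x$ has weight $-1$.
\item $P$ is the group scheme over $\F$ of series $\phi(x)=x+\sum_{a\ge1}t_ax^{2^a}$. Up to regrading, $H^*(P)$ is the cohomology of the Steenrod algebra. We write $g_a$ for the class of $t_1^{2^a}$.
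\end{itemize}

\section{Kervaire Invariants of Tangential Normal Maps}\label{s:kervaire}

For $\nu\in[\CP^m,F/\Top]$ and $1\le q\le m$, let $s_{2q}(\nu)$ be the surgery obstruction of $\nu|\CP^q$. We use the following facts.
\begin{itemize}
\item[(S1)] The $s_{2q}(\nu)$ determine $\nu$. For $m\ge3$, a homotopy $\CP^m$ is determined up to homeomorphism by $s_2,\dots,s_{2m-2}$ \cite[\S14C]{Wal99}.
\item[(S2)] The group $[\CP^m,SF]$ is the torsion subgroup of $[\CP^m,F/O]$, and $\mathcal C(\CP^m)$ is the kernel of $[\CP^m,SF]\to[\CP^m,F/\Top]$ (see \cite{Bru71} and \cite[\S2]{HKX26}).
\item[(S3)] There are classes in $H^{4a-2}(F/\Top;\F)$, nonzero on $\pi_{4a-2}$, which vanish on $SF$ unless $a$ is a power of $2$ \cite{BMM73}.
\end{itemize}

By the Pontryagin--Thom construction and Atiyah duality, an element of $[\CP^m,SF]$ is a class
\[
1+f\in\pi^0(\CP^m_+)=\pi_{-2}X_{m+1},
\]
where $f$ lies in the finite group $\widetilde\pi^0(\CP^m)$. We write $s_{2q}(f)$ for its splitting invariants. Restriction to $\CP^q$ corresponds to the collapse $X_{m+1}\to X_{q+1}$.

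The comodule $MU_*X_w$ is dual to the module of polar parts $x^{-w}MU^*[[x]]/MU^*[[x]]$. It is torsion free and even, so $f$ has Adams--Novikov filtration at least $2$. It therefore defines
\[
\xi(f)\in\Ext^{2,0}_{MU_*MU}(MU_*,MU_*X_{m+1}).
\]
Reduction to mod $2$ homology gives a class $\bar\xi(f)$ in
\[
E(m)=\text{the weight $1$ part of }H^2(P;\F[x]/x^{m+1}).
\]
The image of $\bar\xi(f)$ on the $2$-line of the Adams spectral sequence represents $f$.

For any series $\phi=x+\cdots$, the difference $1/\phi(x)-1/x$ has no pole. Hence the polar part $x^{-2^i}$ is invariant modulo $2$. In mod $2$ homology, pairing with it takes the coefficient of $x^{2^i-1}$, which is thus a $P$-invariant functional on $\F[x]$. The group $H^2(P)$ has basis $g_ag_b$ with $a\le b$ and $a\ne b-1$. So for $1\le 2^i-1\le m$ we can define $\kappa_i(f)\in\F$ by
\[
\langle\bar\xi(f),x^{-2^i}\rangle=\kappa_i(f)\,g_{i-1}^2 .
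\]
Consider the following elements of $E(2^i-1)$:
\[
\theta_i=g_{i-1}^2x^{2^i-1}\quad(i\ge1),\qquad \alpha_i=g_0g_{i-1}x^{2^{i-1}}\quad(i\ge4).
\]
Put $\alpha_i=0$ for $i\le3$.

\begin{lemma}\label{window}
Let $i\ge1$.
\begin{enumerate}
\item The group $E(2^i-1)$ is spanned by $\theta_i$ and $\alpha_i$.
\item The restriction $E(m)\to E(2^i-1)$ is zero for $m\ge3\cdot2^{i-1}-1$. If $i\ge5$, it is zero for $m\ge2^i+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the known structure of $H^3(P)$ \cite{Wan67} and induct on $i$. Put $b=i-1$. The restriction $E(2^i-1)\to E(2^b-1)$ is zero, by induction or because $E(0)=0$. So in the spectral sequence of the $x$-adic filtration, the only terms which can contribute to $E(2^i-1)$ are
\[
g_ag_bx^{2^a+2^b-1},\qquad a\le b,\quad a\ne b-1 .
\]
The first differential multiplies odd powers of $x$ by $g_0x$. The term with $a=0<b$ is the boundary of $g_bx^{2^b-1}$. The terms with $2\le a\le b-2$ are not cycles, since $g_0g_ag_b\ne0$. There remain $a=b$ and, if $b\ge3$, $a=1$. Thus $\dim E(2^i-1)\le1$ for $i\le3$, and $\dim E(2^i-1)\le2$ for $i\ge4$.

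Let $m=2^i+e$ with $0\le e<2^b$. The obstruction to extending a class to $E(m)$ lies in
\[
H^3(P;x^{2^i}\F[x]/x^{m+1})\cong H^3(P;\F[x]/x^{e+1}).
\]
For $\alpha_i$ with $i\ge4$, it is the constant $g_0g_b^2$. For $\theta_i$ it is $g_b^2\tau$, where $\tau(\phi)=1/\phi(x)-1/x$. The coefficient of $x^{2^c-1}$ in $\tau$ is a $1$-cocycle of weight $2^c$, and setting $\phi=x+t_1x^2$ shows that it is $g_c$. Suppose that $\lambda\theta_i+\mu\alpha_i$ extends, with $\mu=0$ if $i\le3$. Then
\[
(\lambda+\mu)g_0g_b^2=0,\qquad \lambda g_cg_b^2=0\quad\text{for }1\le 2^c-1\le e .
\]
Now $g_b^3\ne0$ for all $b$, $g_0g_b^2\neq0$ for $b\ge3$, and $g_1g_b^2\ne0$ for $b\ge4$. Hence $\lambda=\mu=0$ if $e=2^b-1$, and also if $e=1$ and $b\ge4$. Applied to the zero class, this gives the linear independence needed for (1). It then gives (2).
\end{proof}

The next lemma adapts the argument of Browder \cite{Bro69}.

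\begin{lemma}\label{browder}
Let $q=2^i-1$ and $f\in\widetilde\pi^0(\CP^q)$. If $\kappa_i(f)=0$, then $s_{2q}(f)=0$.
\end{lemma}

\begin{proof}
Let $T$ be the Thom spectrum of the fibre of the Wu class $BO\to K(\F,q+1)$. A lift of the normal bundle of $\CP^q$ gives a map $t\colon\Sigma^{2q+2}X_{q+1}\to T$. The class $t_*f$ is the difference of the bordism classes of the source and target of the normal map. By \cite{Bro69,Brn72}, there is a homomorphism $\pi_{2q}T\to\Z/8$ taking it to $4s_{2q}(f)$. We show that $t_*f=0$.

By Lemma~\ref{window}(1), $\bar\xi(f)$ is a multiple of $\alpha_i$. For $i\ge4$, the homology class dual to $x^{2^{i-1}}$ maps to zero in $H_{q-1}T=H_{q-1}MO$, because $\CP^q$ has trivial Stiefel--Whitney classes. Hence $t_*f$ has Adams filtration at least $3$. By dualizing a finite subspectrum of the connective fibre of $S\to H\F$, we can factor it as
\[
S^{2q}\longrightarrow Z_2\longrightarrow Z_1\longrightarrow T,
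\]
where $Z_1,Z_2$ are finite of dimension at most $2q$ and each map is zero in mod $2$ homology.

Let $K=K(\F,q)$, and let $\Phi$ be the fibre of $T\to MO$. The space $BO$ is the homotopy quotient by $K$ of the fibre of the Wu class. The bar filtration therefore gives a map $T\wedge K\to\Phi$ with $2q$-connected cofibre. Both $MO$ and $MO\wedge K$ are wedges of mod $2$ Eilenberg--Mac Lane spectra. So $Z_1\to T$ lifts to $\Phi$, and then to $T\wedge K$. The composite $Z_2\to T\wedge K$ lifts in turn to $\Phi\wedge K$. This spectrum is $(2q-1)$-connected and its $\pi_{2q}$ is killed by $2$. By the Hurewicz theorem, $S^{2q}\to\Phi\wedge K$ is null.
\end{proof}

\section{Frobenius Descent on the Moduli Stack of Formal Groups}\label{s:descent}

Let $\cX_l$ be the stack of formal groups of height at least $l$ over $\F$ (see \cite{Goe08}). Put $A_l=BP_*/(2,v_1,\dots,v_{l-1})$ and
\[
H^s_l(w)=H^s(\cX_l,\omega^w)=\Ext^{s,2w}_{BP_*BP}(BP_*,A_l).
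\]
There are restriction maps $H^s_l(w)\to H^s_{l+1}(w)\to H^s(P)$. They commute with the Frobenius $\Fr\colon H^s_l(w)\to H^s_l(2w)$, which squares cochains. The cocycle $t_1^{2^a}$ defines a class $g_a$ on every $\cX_l$. The goal of this section is the following result.

\begin{theorem}\label{descent}
Let $h\ge12$ be even and let $1\le j\le \frac52h-12$. If $\xi\in H^2_1(2^j)$ restricts to $\kappa g_{j-1}^2$ in $H^2(P)$, then it restricts to $\kappa g_{j-1}^2$ in $H^2_h(2^j)$.
\end{theorem}

Let $P_r\subset P$ be the subgroup defined by $t_a^{2^r}=0$ for all $a$. Let $\cF$ be the universal law over $A_l$, and let $y_n$ be the coefficient of $x^{2^{l+n}}$ in $[2]_{\cF}(x)$. Then $A_l=\F[y_0,y_1,\dots]$. The map $A_l\to A_{l+1}$ sends $y_0$ to $0$ and $y_n$ to $y_{n-1}$.

\begin{lemma}\label{linear}
Let $r<l$. Modulo the elements $t_a^{2^r}$, the Hopf algebroid $(A_l,A_l[t_1,t_2,\dots])$ is that of an action of $P_r$ on $A_l$, given by
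\begin{equation}\label{action}
y_n\longmapsto y_n+\sum_{a=1}^{n}t_a\,y_{n-a}^{2^a}.
\end{equation}
\end{lemma}

\begin{proof}
By \cite[Lemmas 4.3.8 and 4.3.9]{Rav86}, $\cF(x,y)=\cF(x+y,z)$ for a power series $z$ in $x^{2^{l-1}}$ and $y^{2^{l-1}}$. Necessarily $z$ vanishes at $y=0$. Thus $\cF(x,y)=x+y$ whenever $y^{2^{l-1}}=0$. The universal isomorphism $\phi=\sum^{\cF}t_ax^{2^a}\colon\cF'\to\cF$, with $t_0=1$, therefore reduces to $\sum t_ax^{2^a}$. As $[2]_{\cF}$ is a series in $x^{2^l}$, we get $\phi\circ[2]_{\cF'}=[2]_{\cF}\circ\phi=[2]_{\cF}$. Now compare coefficients.
\end{proof}

For $r<l$, let $\mathcal H^s_{r,l}$ be the part of $H^s(P_r;A_l)$ in weights divisible by $2^r$.

\begin{lemma}\label{leray}
Let $r<l$, $2^r\mid w$ and $\xi\in H^2_l(w)$. Suppose that $\xi$ restricts to zero in $\mathcal H^2_{r,l+1}$, and that $\mathcal H^1_{r,l+1}\to\mathcal H^1_{r,l+2}$ is zero in weights at most $w$. Then the image of $\xi$ in $H^2_{l+2}(w)$ lies in the image of $\Fr^r$.
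\end{lemma}

\begin{proof}
Pull back $\Fr^r\colon\cX_l\to\cX_l$ along the flat cover $\operatorname{Spec}A_l\to\cX_l$. The coefficients of an isomorphism have $2^r$-th roots locally in the flat topology, so the pullback is $[\operatorname{Spec}A_l/(\mu_{2^r}\ltimes P_r)]$. Hence $R^s\Fr^r_*\cO$ is the comodule $\mathcal H^s_{r,l}$.

After inverting $y_0$, the action \eqref{action} is left translation on the group of invertible additive series $\sum y_nx^{2^n}$. So $\mathcal H^0_{r,l}$ consists of the $2^r$-th powers, that is, $\Fr^r_*\cO=\cO$. We obtain a Leray spectral sequence
\[
E_2^{p,s}=H^p(\cX_l,\mathcal H^s_{r,l}\otimes\omega^{w/2^r})\Longrightarrow H^{p+s}_l(w).
\]
It is natural in $l$, and its edge map $E_2^{p,0}\to H^p_l(w)$ is $\Fr^r$. The cobar complex for $E_2^{*,s}$ involves $\mathcal H^s_{r,l}$ only in weights at most $w$. The first hypothesis puts $\xi$ in filtration $p\ge1$ on $\cX_{l+1}$. The second puts it in filtration $p=2$ on $\cX_{l+2}$.
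\end{proof}

We apply this in two ways. The first gains one Frobenius, with no bound on the weight.

\begin{proposition}\label{short}
Let $l\ge3$ and $4\mid w$. The image of $H^2_l(w)\to H^2_{l+2}(w)$ lies in the image of $\Fr$.
\end{proposition}

\begin{proof}
We have $H^*(P_1)=\F[e_0,e_1,\dots]$ with $e_a=[t_{a+1}]$. Put $Y_n=y_n^2$. The groups $H^*(P_1;A_l)$ are computed by $A_l[e_0,e_1,\dots]$ with the derivation
\[
dy_0=0,\qquad dy_{n+1}=\rho_n:=\sum_{a=0}^ne_aY_{n-a}^{2^a}.
\]
This is the Koszul complex of the $\rho_n$ over $\F[y_0,Y_1,Y_2,\dots,e_0,e_1,\dots]$.

At a geometric point, $\rho_0,\dots,\rho_n$ vanish exactly when the indices of the first nonzero $e_a$ and of the first nonzero $Y_b$ satisfy $a+b>n$. So the zero loci of $(\rho_0,\dots,\rho_n)$ and of $(e_0,\rho_1,\dots,\rho_n)$ both have codimension $n+1$. Both sequences are homogeneous, hence regular in any order. Put $\Lambda=\F[Y_*,e_*]/(\rho_0,\rho_1,\dots)$, graded by degree in the $e_a$. Since the $y_n$ and $e_a$ have odd weight,
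\[
\mathcal H^1_{1,l}=y_0\Lambda_1,\qquad \mathcal H^2_{1,l}=\Lambda_2 .
\]
In particular, restriction to the next height is always zero on $\mathcal H^1$. Also $\rho_0=e_0Y_0$, and $e_0$ is not a zero divisor modulo $(\rho_1,\rho_2,\dots)$. Therefore
\begin{equation}\label{ann}
\operatorname{Ann}_\Lambda(e_0)=Y_0\Lambda .
\end{equation}

Let $\theta\in\Lambda_2$ be the restriction of a class in $H^2_l(w)$. For $a\ge0$, define a derivation $\partial_a$ of $\Lambda$ by
\[
\partial_aY_n=Y_{n-a}^{2^a},\qquad \partial_ae_a=e_0,\qquad\partial_ae_n=0\quad(n\ne a),
\]
where $Y_n=0$ for $n<0$. For $a\ge1$, these derivations give the action of $P_2/P_1$. This follows from \eqref{action} and from the term $t_1\otimes t_a^2$ in the coproduct of $t_{a+1}$. Since $\theta$ extends to $P_2$, we have $\partial_a\theta=0$ for $a\ge1$.

Modulo $4$, the weights of $Y_n$, $e_0$ and $e_a$ $(a\ge1)$ are $2$, $1$ and $3$. As $4\mid w$, each monomial of $\theta$ has odd total degree in $e_0$ and the $Y_n$. Thus $\partial_0\theta=\theta$.

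The derivation $\sum_{a\ge0}e_a\partial_a$ sends $Y_n$ to $\rho_n=0$ and $e_n$ to $e_0e_n$. It therefore vanishes on $\Lambda_2$. Applying it to $\theta$ gives $e_0\theta=0$. By \eqref{ann}, $\theta$ is divisible by $Y_0$, so it restricts to zero in $\mathcal H^2_{1,l+1}$. Now Lemma~\ref{leray} applies.
\end{proof}

The second application gains many Frobenius steps at once, in a bounded range of weights. It needs a vanishing lemma.

\begin{lemma}\label{may}
Let $u>2^r$ be an integer whose residue modulo $2^r$ lies strictly between $0$ and $2^{r-3}$. Then $H^1(P_r)$ and $H^2(P_r)$ vanish in weight $u$.
\end{lemma}

\begin{proof}
The May spectral sequence has $E_1=\F[R_{b,c}:0\le b<r,\ b<c]$. Here $R_{b,c}=[t_{c-b}^{2^b}]$ has weight $2^c-2^b$, and
\[
d_1R_{b,c}=\sum_{b<e<\min(c,r)}R_{b,e}R_{e,c}.
\]
A generator of weight greater than $2^r$ has residue at least $2^{r-1}$. This settles $H^1$.

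Suppose $R_{b,c}R_{b',c'}$ has weight $u$, with $c\le c'$. Then $c'\ge r$. If also $c\ge r$, the residue is $0$ or at least $2^{r-2}$. So $c<r$ and $0<2^c-2^b-2^{b'}<2^{r-3}$. Positivity forces $b'<c$ and $2^c-2^b-2^{b'}\ge2^{c-2}$, whence $c<r-1$. The differential of our monomial then contains $R_{b,c}R_{b',r-1}R_{r-1,c'}$. This term occurs in the differential of no other monomial. So $d_1$ is injective on $E_1$ in degree $2$ and weight $u$.
\end{proof}

\begin{proposition}\label{long}
Let $r<l$, $r<i$ and $2^i<2^{r-3}(2^l-1)$. The image of $H^2_l(2^i)\to H^2_{l+2}(2^i)$ lies in the image of $\Fr^r$.
\end{proposition}

\begin{proof}
Let $J(n)\subset A_l$ be spanned by the monomials $\prod y_a^{n_a}$ with $\sum n_a2^a=n$. Formula \eqref{action} defines an action of all of $P$ on $J(n)$. With each $y_a$ in cohomological degree $1$, this is Miller's description of the Brown--Gitler module. Thus $J(n)$ is the injective unstable module over the Steenrod algebra $\mathcal A$ which represents $M\mapsto(M^n)^*$. The map $A_l\to A_{l+1}$ kills $J(n)$ for $n$ odd, and $J(2n)\to J(n)$ represents the dual of $Sq^n\colon M^n\to M^{2n}$ (see \cite[Chapter 2]{Sch94}).

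We claim that restriction to $A_{l+1}$ kills the part of $\mathcal H^s_{r,l}$ coming from $J(n)$, for $s=1,2$ and $0<n<2^{r-3}$. Give $t_a$ degree $2^a-1$ and $y_a$ degree $-1$. This grades $H^s(P_r;J(n))$, and degree is congruent to weight modulo $2^r$. So let $d$ be a degree divisible by $2^r$. Filtering $J(n)$ by polynomial degree shows that the degree $d$ part is built from $H^s(P_r)$ in weights $d+1,\dots,d+n$. It vanishes trivially for $d<0$, and by Lemma~\ref{may} for $d>0$.

For $d=0$, the cobar complexes of $P_r$ and $P$ agree. The group is then
\[
\Ext^s_{\mathcal A}(\F,J(n))=\bigl((D_s\F)^n\bigr)^*,
\]
where $D_s$ is the $s$-th derived functor of destabilization. Lannes and Zarati \cite{LZ87} proved that $D_s(\Sigma^{1-s}M)\cong\Sigma R_sM$ for every unstable $M$, where $R_s$ is the Singer functor. Taking $M=\Sigma^{s-1}\F$ shows that $D_s\F$ is the suspension of an unstable module. So $Sq^n$ vanishes on its elements of degree $n$, for every $n$. This proves the claim.

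Elements of $J(n)$ have weight at least $n(2^l-1)$. Hence only $n<2^{r-3}$ occurs in weights at most $2^i$, and the same holds with $l+1$ in place of $l$. It remains to consider $J(0)=\F$. The group $H^1(P_r)$ vanishes in weights divisible by $2^r$. A class in $H^2_l(2^i)$ restricts in $H^2(P)$ to a multiple of $g_{i-1}^2$, which vanishes on $P_r$ because $i>r$. Now Lemma~\ref{leray} applies.
\end{proof}

\subsection*{Proof of Theorem~\ref{descent}}
In weights less than $2^h-1$, the cobar complexes of $\cX_h$ and $P$ coincide. This settles $j<h$. Since $\Fr(g_a^2)=g_{a+1}^2$, it suffices in general to show that $\xi|\cX_h$ is an iterated Frobenius of a class of weight $2^a$ with $1\le a<h$.

Let $j\ge h$ and $i=\min(j,2h-9)$. Starting on $\cX_4$, apply Proposition~\ref{short} $j-i$ times. As $4+2(j-i)\le h-2$, the class $\xi|\cX_{h-2}$ is $\Fr^{j-i}$ of a class of weight $2^i$. Proposition~\ref{long} applies to that class with $l=h-2$ and $r=h-3$. It gives $a=i-h+3\le h-6$. \hfill$\square$

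\section{Orientations for Norms of Real Bordism}\label{s:orient}

In this section all spectra are $2$-local. Fix $h\ge1$ and a nontrivial cyclic $2$-group $K$, with real regular representation $\rho$. For a nontrivial subgroup $H$, let $H'$ be its subgroup of index two and $\sigma_H$ its sign representation. The Euler class of a representation $W$ is $a_W$. Let $MU^{((K))}=N_{C_2}^KMU_{\mathbb R}$. We use three known facts.
\begin{itemize}
\item[(R1)] The Gap Theorem: $\pi^K_{-2}(S^{n\rho}\wedge MU^{((K))})=0$ for all $n\in\Z$ \cite[\S8]{HHR16}.
\item[(R2)] The Mackey functor $\underline\pi_0MU^{((K))}$ is constant \cite[\S\S6--7]{HHR16}. Thus $\operatorname{tr}_{H'}^H(1)=2$.
\item[(R3)] $\bar v_h\,a_\sigma^{2^{h+1}-1}=0$ in $\pi^{C_2}_\star MU_{\mathbb R}$, where $\sigma=\sigma_{C_2}$ \cite{HK01}.
\end{itemize}
Put
\[
R=\bigl(N_{C_2}^K\bar v_h\bigr)^{-1}MU^{((K))},
\]
and let $B_K$ be its underlying homotopy ring, which is even. Statement (R1) and the relation $\operatorname{tr}_{H'}^H(1)=2$ pass to $R$. The idea of taking norms of (R3) appears in \cite{DLS22}.

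\begin{lemma}\label{nil}
The spectrum $R$ is cofree, and $a_{\sigma_H}^{2^h|H|}=0$ in $\pi^H_\star R$ for every nontrivial $H\subset K$.
\end{lemma}

\begin{proof}
Let $W=\operatorname{Ind}_{C_2}^H(2^{h+1}-1)\sigma$. Since $N_{C_2}^H\bar v_h$ is a unit in $R$, the norm of (R3) gives $a_W=0$. So $R$ is an $H$-equivariant retract of the function spectrum $R^{S(W)_+}$. As $H$ acts freely on $S(W)$, the case $H=K$ shows that $R$ is cofree. Since $\dim W\le2^h|H|$, obstruction theory gives an $H$-map $S(W)\to S(2^h|H|\sigma_H)$. Hence $a_W$ divides $a_{\sigma_H}^{2^h|H|}$.
\end{proof}

Thus $R$ is the cofree spectrum on an $E_\infty$ ring with $K$-action. In particular, $R$-cohomology has norms.

\begin{proposition}\label{orient}
Let $V$ be a complex vector bundle over a finite complex $Y$, both with trivial $K$-action. There is a $K$-map $Y^{2^{h+3}V\otimes(\rho-|K|)}\to R$ whose underlying class is $1\in R^0(Y)$.
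\end{proposition}

\begin{proof}
The identities $\operatorname{Ind}_{H'}^K1-2\operatorname{Ind}_H^K1=\operatorname{Ind}_H^K(\sigma_H-1)$ give
\[
\rho-|K|=\sum_{1\ne H\subset K}\tfrac{|H|}{2}\operatorname{Ind}_H^K(\sigma_H-1).
\]
By taking norms and products, it suffices to construct for each $H$ an $H$-map $Y^{nV\otimes(\sigma_H-1)}\to R$ with underlying class $1$, where $n=2^{h+2}|H|$.

For any $n$ and any $H/H'$-complex $Z$, let $T_n^*(Z)$ be the $H$-equivariant $R$-cohomology of $Y^{nV\otimes(\sigma_H-1)}\wedge Z_+$. There are products $T_n^*\otimes T_n^*\to T_{2n}^*$. They are graded commutative because the bundles are complex. Let $Z^N=S((N+1)\sigma_H)$, the $N$-skeleton of the free contractible $H/H'$-complex $Z^\infty$.

We claim that if $u\in T_n^0(Z^N)$ extends to $Z^{N+1}$, then $u^2$ extends to $Z^{2N}$. Consider $\delta u\in T_n^1(Z^\infty,Z^N)$. The inclusion $Z^N\to Z^{N+1}$ is $H'$-equivariantly null-homotopic, so $\delta u$ restricts to zero on $H'$. By (R2),
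\[
2\,\delta u=\operatorname{tr}_{H'}^H\operatorname{res}_{H'}^H\delta u=0 .
\]
Put $Q=Z^\infty\times Z^N\cup Z^N\times Z^\infty$. It contains the $(2N+1)$-skeleton of $Z^\infty\times Z^\infty$. So the diagonal compresses, relative to $Z^N$, to an equivariant map
\[
\Delta\colon(Z^{2N},Z^N)\longrightarrow(Q,Z^N\times Z^N),
\]
and $\Delta$ is unique up to equivariant homotopy relative to $Z^N$. In particular, $\Delta$ is homotopic to its transpose. In $T_{2n}^1(Z^{2N},Z^N)$ we therefore have
\[
\delta(u^2)=\Delta^*(\delta u\times u+u\times\delta u)=2\Delta^*(\delta u\times u)=0 .
\]
This proves the claim.

Quaternion multiplication trivializes $4\sigma_H$ equivariantly over $Z^3$. This gives a class in $T_4^0(Z^3)$ which restricts to $1$ on $Z^0=H/H'$. Applying the claim $c$ times gives such a class in $T^0_{2^{c+2}}(Z^M)$, with $M=2^c+2$. Take $2^c=2^h|H|$, and compare the cofibre sequences
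\[
Z^0_+\to S^0\to S^{\sigma_H},\qquad Z^M_+\to S^0\to S^{(M+1)\sigma_H}.
\]
The obstruction to extending the class $1$ from $Z^0$ to a point is divisible by $a_{\sigma_H}^M$. This is zero by Lemma~\ref{nil}.
\end{proof}

The group $K$ acts on $B_K[[x]]$, the underlying $R$-cohomology of $\CP^\infty$. Put $N_K=\prod_{g\in K}g(x)$. Evaluation on the strict isomorphisms $g(x)$ maps the cobar complex of $MU_*X_w$ to the cochains of $K$ with values in $B_K\otimes_{MU_*}MU_*X_w$. So a cobar cocycle $\xi$ and a $K$-invariant Laurent series $W$ with pole of order at most $w$ give a cocycle $\langle\xi,W\rangle$ on $K$ with values in $B_K$.

\begin{proposition}\label{gap}
Let $f\in\widetilde\pi^0(\CP^{w-1})$. Let $i>0$ be divisible by $2^{h+3}$, with $i|K|\le w$. Then
\[
\langle\xi(f),N_K^{-i}\rangle=0\quad\text{in the weight $i|K|$ part of }H^2(K;B_K).
\]
\end{proposition}

\begin{proof}
Let $Y=\CP^{i|K|-1}$ and $R'=S^{-2i\rho}\wedge R$. The norm from the trivial group of the Thom class $x^{-i}$ is a $K$-map $Y^{-iL\otimes\rho}\to R'$. Multiply it by the class for $iL\otimes(\rho-|K|)$ given by Proposition~\ref{orient}. We get a $K$-map
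\[
U\colon X_w\longrightarrow X_{i|K|}\longrightarrow R'
\]
with trivial action on the source and with underlying class $N_K^{-i}$. The composite $Uf$ lies in $\pi_{-2}(R')^{hK}$, which is zero by (R1) and Lemma~\ref{nil}.

The evaluation map above is induced by a map from the Adams--Novikov spectral sequence of $X_w$ to the homotopy fixed point spectral sequence of $X_w\wedge R$. To obtain it, smash the cosimplicial map of \cite[\S11.3]{HHR16} with $X_w$. Composing with $U$ shows that $\langle\xi(f),N_K^{-i}\rangle\in H^2(K;\pi_0R')$ is a permanent cycle representing $Uf=0$. A differential hitting it would have to come from $H^0(K;\pi_{-1}R')=0$. So the class is zero.
\end{proof}

\section{The Kervaire Invariant on \texorpdfstring{$\CP^{2^j-1}$}{CP(2\^{}j-1)}}\label{s:detect}

\begin{theorem}\label{main}
If $j\ge80$ and $f\in\widetilde\pi^0(\CP^{2^j-1})$, then $\kappa_j(f)=0$.
\end{theorem}

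\begin{proof}
Let $n\ge7$ be the largest integer with $2^{n-1}+2n+2\le j$. Put $h=2^{n-1}$ and $k=j-n$. Then
\begin{equation}\label{numbers}
k\ge h+n+2,\qquad j\le2h+2n+3\le\tfrac52h-12 .
\end{equation}
Fix a cobar cocycle $\xi$ representing $\xi(f)$. We shall compute one of its values in two ways.

\smallskip\noindent
\emph{Step 1: the formal group.}
Let $\zeta$ be a primitive $2^n$-th root of unity and $\pi=\zeta-1$. Let $\Bbbk=\overline{\mathbb F}_2$, and let $\cO$ be the ring of Witt vectors of $\Bbbk$ with $\zeta$ adjoined. A bar denotes reduction modulo $\pi$. Let $\cF$ be the Lubin--Tate law of $\mathbb Q_2(\zeta)$ with $[\pi](x)=\pi x+x^2$, regarded over $\cO$. Its reduction has height $h$. The automorphism $\gamma=[\zeta]$ generates a group $G$ of order $2^n$ which contains $[-1]$. We have $\bar\gamma(x)=x+bx^2+\cdots$ with $b\ne0$, and this remains true in any coordinate. Let $G'=\langle\gamma^2\rangle$.

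The ring $\operatorname{End}(\bar\cF)$ is the maximal order of a central division algebra of degree $h$ over $\mathbb Q_2$. The subfield $\mathbb Q_2(\zeta^2)$ has degree $h/2$, so its centralizer is a quaternion division algebra over it. This centralizer contains the unramified quadratic extension, and hence an element of order three. Choose a coordinate on $\bar\cF$ in which this element acts linearly, and lift the coordinate to $\cF$. Then $\bar\cF$ and $\bar\gamma^2$ are unchanged when $x$ is rescaled by a primitive cube root of unity. Consequently:
\begin{equation}\label{three}
\parbox{0.85\textwidth}{a homogeneous polynomial of weight prime to $3$ in the coefficients of a law and of strict isomorphisms vanishes when evaluated on $\bar\cF$ and powers of $\bar\gamma^2$.}
\end{equation}

\smallskip\noindent
\emph{Step 2: integrality.}
Let $K=G$ or $G'$. Following \cite[\S11]{HHR16}, adjoin a unit $u$ of weight $1$ on which $\gamma$ acts by $\zeta$. The automorphisms in $K$ become strict isomorphisms between $u^{-1}\cF(ux,uy)$ and its translates. Since $v_h(\cF)$ is a unit, they are classified by a $K$-equivariant graded ring map $B_K\to\cO[u^{\pm1}]$. We now set $u=1$, and write $N_K=\prod_{g\in K}g(x)\in\cO[[x]]$ for the product of the automorphisms. Up to sign, this is the image of the series $N_K$ of Section~\ref{s:orient}.

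For a $K$-invariant $W\in x^{-2^j}\cO[[x]]$, we obtain a $2$-cocycle $\langle\xi,W\rangle$ on $K$ with values in the trivial module $\cO$. There is a unique function
\[
c_W\colon K\longrightarrow|K|^{-1}\cO\qquad\text{with}\qquad dc_W=\langle\xi,W\rangle .
\]
It is linear in $W$ and compatible with restriction from $G$ to $G'$.

Let $W=N_K^{-i}$, with $2^{h+3}\mid i$ and $0<i|K|\le 2^j$. By Proposition~\ref{gap} and uniqueness, the values of $c_W$ are images of elements of $B_K$ of weight $i|K|$. In particular they lie in $\cO$. If $K=G'$ and $i$ is a power of $2$, they lie in $\pi\cO$, by \eqref{three}.

\smallskip\noindent
\emph{Step 3: the first computation.}
Put $U=N_G^{-2^k}$ and $N=N_{G'}$. The ring $\cO[[x]]$ is free of rank $|G'|$ over the normal ring $\cO[[N]]$, so $\cO[[x]]^{G'}=\cO[[N]]$. The series $N_G=N\cdot\gamma(N)$ is $N^2$ times a unit of this ring. Thus
\[
U=\sum_{i\le2^{k+1}}a_iN^{-i},\qquad a_i\in\cO .
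\]
Since $U$ is a $2^k$-th power, differentiation with respect to $N$ gives $ia_i\in2^k\cO$. We have
\[
c_U(\gamma^2)=\sum_{i=1}^{2^{k+1}}a_i\,c_{N^{-i}}(\gamma^2),
\]
and every term lies in $\pi\cO$:
\begin{itemize}
\item If $2^{h+3}\nmid i$, then $a_i\in2^{k-h-2}\cO\subset2^n\cO$ by \eqref{numbers}, while $|G'|=2^{n-1}$.
\item If $2^{h+3}\mid i$ and $2^k\nmid i$, then $a_i\in2\cO$ and $c_{N^{-i}}(\gamma^2)\in\cO$.
\item If $i=2^k$ or $i=2^{k+1}$, then $c_{N^{-i}}(\gamma^2)\in\pi\cO$.
\end{itemize}
By Step 2 for $K=G$, we also have $c_U(\gamma)\in\cO$. Therefore
\begin{equation}\label{first}
\langle\xi,U\rangle(\gamma,\gamma)=2c_U(\gamma)-c_U(\gamma^2)\equiv0\pmod\pi .
\end{equation}

\smallskip\noindent
\emph{Step 4: the second computation.}
Let $z_r\in\Bbbk[[x]]$ be the product of the translates of $x$ under the subgroup of $G$ of order $2^r$. The invariants of that subgroup form the ring $\Bbbk[[z_r]]$. The next larger subgroup acts on this ring through an involution $z_r\mapsto z_r(1+\lambda z_r+\cdots)$. Hence $z_{r+1}^{-1}\equiv z_r^{-2}+\lambda z_r^{-1}$ modulo $\Bbbk[[x]]$. By induction, the polar part of $\bar N_G^{-1}$ is a monic additive polynomial in $x^{-1}$. So
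\[
\bar U\equiv x^{-2^j}+\sum_{i=k}^{j-1}\lambda_ix^{-2^i}\pmod{\Bbbk[[x]]},\qquad\lambda_i\in\Bbbk .
\]
Each $\langle\xi,x^{-2^i}\rangle$ is a cocycle modulo $2$, and defines a class in $H^2_1(2^i)$. By \eqref{numbers} and Theorem~\ref{descent},
\[
\langle\xi,x^{-2^i}\rangle\equiv\kappa_i(f)\,[t_1^{2^{i-1}}|t_1^{2^{i-1}}]+d\beta_i\pmod{(2,v_1,\dots,v_{h-1})}
\]
for some $\beta_i\in MU_*MU$ of weight $2^i$. Here $t_1$ is the coefficient of $x^2$ in a strict isomorphism. In $\Bbbk$ we have $d\beta_i(\bar\gamma,\bar\gamma)=\beta_i(\bar\gamma^2)$, and this is zero by \eqref{three}. Moreover $\kappa_i(f)=0$ for $i<j$, by Lemma~\ref{window}(2). Hence
\[
\langle\xi,U\rangle(\gamma,\gamma)\equiv\kappa_j(f)\,b^{2^j}\pmod\pi .
\]
Since $b\ne0$, comparison with \eqref{first} gives $\kappa_j(f)=0$.
\end{proof}

\section{Homeomorphism Classification and Free Circle Actions}\label{s:class}

\begin{theorem}\label{image}
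Let $m\ge3$, and let $I_m$ be the image of $[\CP^m,SF]\to[\CP^m,F/\Top]$. Then $I_m$ has order at most $2$. It is zero unless $m\in\cE$ or $m=2^i-1$ with $i\le79$. In the latter case it restricts to zero on $\CP^{m-1}$.
\end{theorem}

\begin{proof}
Suppose $f$ has nonzero image, and let $q$ be least with $s_{2q}(f)\ne0$. Tangential normal maps have zero signature obstruction, so $q$ is odd. By (S1), the map $\CP^q\to F/\Top$ factors through the generator of $\pi_{2q}(F/\Top)$. By (S3), $q=2^i-1$ for some $i$. Lemma~\ref{browder} gives $\kappa_i(f)\ne0$, so $i\le79$ by Theorem~\ref{main}.

By Lemma~\ref{window}(2), we have $2^i-1\le m\le3\cdot2^{i-1}-2$, and $m\le2^i$ if $i\ge5$. These are the listed values of $m$. The integer $i$ is determined by $m$, so restriction to $\CP^q$ embeds $I_m$ in $\pi_{2q}(F/\Top)=\Z/2$. If $m=2^i-1$, then $q=m$, which gives the last assertion.
\end{proof}

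\subsection*{Proof of Theorem C}
Part (1) follows from Theorem~\ref{main} and Lemma~\ref{browder}. Part (2) follows from Theorem~\ref{image} and (S2). \hfill$\square$

\subsection*{Proof of Theorem A}
Homeomorphisms preserve the Pontryagin classes, by Novikov's theorem and the absence of torsion. Conversely, let two smooth homotopy $\CP^m$'s have the same Pontryagin classes. Their normal invariants differ by a torsion element of $[\CP^m,F/O]$. By (S2), their topological normal invariants differ by an element of $I_m$. If $m\notin\cE$, this element vanishes on $\CP^{m-1}$, so the manifolds are homeomorphic by (S1). This proves (1), and (2) is a special case. The last statement follows from $|I_m|\le2$. \hfill$\square$

\medskip
For Theorem B we must also treat normal maps which are not tangential. The parity statement \eqref{parity} below is essentially the theorem of Kitada and Nagura \cite{KN16}. We include a short proof.

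\begin{proposition}\label{signature}
Suppose that $I_m=0$. Let $\nu\in[\CP^m,F/O]$ satisfy $s_{4k}(\nu)=0$ for some $k$ with $1\le k\le m/2$. Then $s_{2q}(\nu)=0$ for all odd $q\le m$.
\end{proposition}

\begin{proof}
Localize at $2$. There is a splitting $F/O\simeq BSO\times\operatorname{cok}J$ in which $BSO\to F/O$ lifts $\psi^3-1$ \cite[Theorem 5.18]{MM79}. The second component of $\nu$ is torsion, so it vanishes in $[\CP^m,F/\Top]$ by (S2) and the hypothesis. We may thus assume that $\nu$ comes from a class
\[
\beta=\sum_a n_a(L^a_{\mathbb R}-2)\in\widetilde{KO}(\CP^m)_{(2)},\qquad n_a\in\Z_{(2)}.
\]
Put $y=4\sinh^2x$. Then $y_a=4\sinh^2(ax)=a^2y+\cdots$ is an integral polynomial in $y$. The inverse of the Hirzebruch class of $(\psi^3-1)\beta$ is
\[
\prod_a\Bigl(\frac{\tanh 3ax}{3\tanh ax}\Bigr)^{n_a}=\prod_a\Bigl(1-\frac{2y_a}{3(1+y_a)}\Bigr)^{n_a}=1+2\sum_{l\ge1}b_ly^l ,
\]
where $b_l\in\Z_{(2)}$ and $b_1=-\frac13\sum n_aa^2$. The opposite sign convention for normal invariants only replaces $n_a$ by $-n_a$. The substitution $z=\sinh x$ gives
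\[
\operatorname{Res}_{x=0}\ y^l\coth^{2k+1}x\,dx=4^l\operatorname{Res}_{z=0}\ z^{2l-2k-1}(1+z^2)^k\,dz=4^l\binom kl .
\]
By the signature theorem, $s_{4k}(\nu)=0$ means that $\sum_{l\ge1}b_l4^l\binom kl=0$. Dividing by $4k$ gives
\[
b_1+\sum_{l\ge2}b_l\,\frac{4^{l-1}}{l}\binom{k-1}{l-1}=0 .
\]
Each $4^{l-1}/l$ with $l\ge2$ is even in $\Z_{(2)}$. Hence
\begin{equation}\label{parity}
\sum_a n_aa\equiv0\pmod2 .
\end{equation}
The total Stiefel--Whitney class $w(\beta)=(1+x)^{\sum n_aa}$ is therefore a polynomial in $x^2$. Since $\nu$ factors through $\beta$, it kills every mod $2$ cohomology class of $F/\Top$ of degree $2$ modulo $4$. Sullivan's formula \cite[Theorem 4.9]{MM79} expresses the Kervaire obstructions linearly in such classes, so they vanish.
\end{proof}

\subsection*{Proof of Theorem B}
By Theorem~\ref{image}, $I_m=0$. Suppose that $\Sigma\in bP_{2m}$ carries a smooth free circle action. The orbit space is a smooth homotopy $\CP^{m-1}$; let $\nu_0$ be its normal invariant. The associated disc bundle $W$ has boundary $\Sigma$, and is a homotopy smoothing of the complement of an open disc in $\CP^m$.

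The obstruction to extending $\nu_0$ over $\CP^m$ is the normal invariant of $\Sigma$, which is zero. An extension $\nu$ has $s_{2m-2}(\nu)=0$, so $s_{2m}(\nu)=0$ by Proposition~\ref{signature}. Hence $\nu$ is realized by a smooth homotopy $\CP^m$. Removing an open disc from it gives a manifold with the same normal invariant as $W$. By the $\pi$-$\pi$ theorem the two are diffeomorphic, so $\Sigma$ is the standard sphere. In these dimensions the Kervaire sphere is not standard \cite{Bro69,HHR16}. \hfill$\square$

\begin{corollary}\label{smoothable}
Let $m\ge6$ be even, with $m\notin\cE$. A closed topological manifold $M$ homotopy equivalent to $\CP^m$ is smoothable if and only if both of the following hold.
\begin{enumerate}
\item Its splitting invariants $s_2,s_6,\dots,s_{2m-2}$ vanish.
\item Its rational Pontryagin classes are those of a vector bundle stably fibre homotopy equivalent to the tangent bundle of $\CP^m$.
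\end{enumerate}
\end{corollary}

\begin{proof}
If $M$ is smooth, then (2) holds by uniqueness of the Spivak fibration, and (1) follows from Proposition~\ref{signature} with $2k=m$. Conversely, (2) gives a smooth normal invariant with the same signature invariants as $M$. Its top obstruction vanishes, so it is realized by a smooth manifold, which satisfies (1). By (S1), this manifold is homeomorphic to $M$.
\end{proof}

\begin{thebibliography}{BMM73}

\bibitem[Bro69]{Bro69} W. Browder, \emph{The Kervaire invariant of framed manifolds and its generalization}, Ann. of Math. 90 (1969), 157--186.

\bibitem[Brn72]{Brn72} E. H. Brown, Jr., \emph{Generalizations of the Kervaire invariant}, Ann. of Math. 95 (1972), 368--383.

\bibitem[Bru71]{Bru71} G. Brumfiel, \emph{Homotopy equivalences of almost smooth manifolds}, Comment. Math. Helv. 46 (1971), 381--407.

\bibitem[BMM73]{BMM73} G. Brumfiel, I. Madsen and R. J. Milgram, \emph{PL characteristic classes and cobordism}, Ann. of Math. 97 (1973), 82--159.

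\bibitem[CJM85]{CJM85} R. L. Cohen, J. D. S. Jones and M. E. Mahowald, \emph{The Kervaire invariant of immersions}, Invent. Math. 79 (1985), 95--123.

\bibitem[DLS22]{DLS22} Z. Duan, G. Li and X. D. Shi, \emph{Vanishing lines in chromatic homotopy theory}, arXiv:2204.08600.

\bibitem[Goe08]{Goe08} P. G. Goerss, \emph{Quasi-coherent sheaves on the moduli stack of formal groups}, arXiv:0802.0996.

\bibitem[HHR16]{HHR16} M. A. Hill, M. J. Hopkins and D. C. Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann. of Math. 184 (2016), 1--262.

\bibitem[HKX26]{HKX26} Y. Hou, H. J. Kong and Z. Xu, \emph{Exotic smooth structures on complex projective spaces}, arXiv:2611.08406.

\bibitem[Hsi66]{Hsi66} W.-C. Hsiang, \emph{A note on free differentiable actions of $S^1$ and $S^3$ on homotopy spheres}, Ann. of Math. 83 (1966), 266--272.

\bibitem[HK01]{HK01} P. Hu and I. Kriz, \emph{Real-oriented homotopy theory and an analogue of the Adams--Novikov spectral sequence}, Topology 40 (2001), 317--399.

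\bibitem[IK04]{IK04} Y. Igarashi and Y. Kitada, \emph{Non-existence of free $S^1$-actions on Kervaire spheres in dimensions less than 130}, RIMS K\^oky\^uroku 1393 (2004).

\bibitem[Kas26]{Kas26} R. Kasilingam, \emph{Diffeomorphism classification of smooth structures and tangential homotopy types of $\CP^m$ for $5\le m\le8$}, arXiv:2604.27521.

\bibitem[Kit06]{Kit06} Y. Kitada, \emph{Non-existence of free $S^1$-actions on Kervaire spheres}, RIMS K\^oky\^uroku 1517 (2006).

\bibitem[KN16]{KN16} Y. Kitada and M. Nagura, \emph{The first Pontrjagin classes of homotopy complex projective spaces}, arXiv:1612.01665.

\bibitem[KW15]{KW15} N. Kitchloo and W. S. Wilson, \emph{The $ER(n)$-cohomology of $BO(q)$ and real Johnson--Wilson orientations for vector bundles}, Bull. London Math. Soc. 47 (2015), 835--847.

\bibitem[LZ87]{LZ87} J. Lannes and S. Zarati, \emph{Sur les foncteurs d\'eriv\'es de la d\'estabilisation}, Math. Z. 194 (1987), 25--59.

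\bibitem[MM79]{MM79} I. Madsen and R. J. Milgram, \emph{The classifying spaces for surgery and cobordism of manifolds}, Ann. of Math. Studies 92, Princeton University Press, 1979.

\bibitem[Rav86]{Rav86} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

\bibitem[Sch94]{Sch94} L. Schwartz, \emph{Unstable modules over the Steenrod algebra and Sullivan's fixed point set conjecture}, University of Chicago Press, 1994.

\bibitem[Wal99]{Wal99} C. T. C. Wall, \emph{Surgery on compact manifolds}, second edition, Amer. Math. Soc., 1999.

\bibitem[Wan67]{Wan67} J. S. P. Wang, \emph{On the cohomology of the mod-$2$ Steenrod algebra and the non-existence of elements of Hopf invariant one}, Illinois J. Math. 11 (1967), 480--490.

\end{thebibliography}
\end{document}
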